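\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Mol}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dLip}{d_{\mathrm{Lip}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\quad}

\title[Smooth spaces at Lipschitz distance one]{Asymptotically smooth and uniformly convex Banach spaces at Lipschitz distance one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct continuum many asymptotically uniformly smooth Banach spaces
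with separable duals such that any two are at Lipschitz distance one and
none embeds linearly into another. They are assembled from $c_0$-saturated
spaces that absorb $\ell_2$ in the Lipschitz category. A separate argument
gives two nonseparable uniformly convex spaces that are at Lipschitz
distance one and are not isomorphic. The separable reflexive case remains
open.
\end{abstract}
\maketitle

\section{Introduction}

A basic question in nonlinear Banach space theory is whether Lipschitz
homeomorphic spaces must be linearly isomorphic; see \cite{BL}. Aharoni and
Lindenstrauss \cite{AL78} gave a nonseparable, nonreflexive counterexample.
The positive results depend on convexity or smoothness. By Heinrich and
Mankiewicz \cite{HM}, Lipschitz homeomorphic separable reflexive spaces are
isomorphic to complemented subspaces of each other. By Godefroy, Kalton and
Lancien \cite{GKL}, the class of spaces that embed into $c_0$ is stable
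under Lipschitz homeomorphisms.

The first separable counterexample is due to OpenAI \cite{OAI1}. A second
preprint \cite{OAI2} gives a separable space $Z$ that contains no copy of
$c_0$ and is Lipschitz homeomorphic to $Z\oplus c_0$. Tanaka
\cite[Theorem~1.1]{T} then found a nonisomorphic separable pair for which
\[
 \dLip(X,Y)=\inf_f\Lip(f)\Lip(f^{-1})
\]
equals one. Here $f$ ranges over the Lipschitz homeomorphisms of $X$ onto
$Y$, and all spaces are real. The spaces of \cite{OAI1} and \cite{T}
contain Lipschitz-free spaces, and hence $\ell_1$. Tanaka's pair is
distinguished by a complemented subspace.

We strengthen Tanaka's theorem in three respects. Our spaces are
asymptotically uniformly smooth and have separable duals, they are
distinguished by linear embeddability, and there are as many of them as
separability allows. Call a bijection $f$ an \emph{$L$-equivalence} if
$f(0)=0$ and $\max\{\Lip(f),\Lip(f^{-1})\}\le L$.

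\begin{theorem}\label{thm:main}
There are asymptotically uniformly smooth Banach spaces $\X_S$,
$S\subset\N$, with separable duals, such that for all $S,T\subset\N$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for every $\eps>0$ there is a $(1+\eps)$-equivalence of $\X_S$ onto
$\X_T$, so that $\dLip(\X_S,\X_T)=1$;
\item $\X_S$ is isomorphic to a subspace of $\X_T$ if and only if
$S\subset T$.
\end{enumerate}
In particular, continuum many of these spaces are pairwise incomparable
under linear embedding.
\end{theorem}

The building blocks come from an absorption theorem. A space is
\emph{$c_0$-saturated} if each of its closed infinite-dimensional subspaces
contains a copy of $c_0$.

\begin{theorem}\label{thm:absorb}
For every $\eps>0$ there are a $c_0$-saturated Banach space $Y$ with
separable dual, a space $X$ isomorphic to $Y\oplus\ell_2$ and containing
$\ell_2$ isometrically, and a $(1+\eps)$-equivalence of $X$ onto $Y$. Both
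spaces satisfy the smoothness inequality \eqref{eq:smooth} with $r=8/7$ and
an absolute constant $C$.
\end{theorem}

Thus the theorem of \cite{GKL} on subspaces of $c_0$ has no analogue for
$c_0$-saturated spaces, even asymptotically uniformly smooth ones. If
separability is dropped, the examples can be made superreflexive.

\begin{theorem}\label{thm:uc}
Let $\Gamma$ be uncountable, let $p_j=2-1/(j+1)$, and put
\[
 Y=\Bigl(\bigoplus_{j\ge1}\ell_{p_j}(\Gamma)\Bigr)_2,
 \qquad X=\ell_2(\Gamma)\oplus_2Y.
\]
These spaces are uniformly convex and uniformly smooth. For every $\eps>0$
there is a $(1+\eps)$-equivalence of $X$ onto $Y$, but $\ell_2(\Gamma)$ does
not embed linearly into $Y$.
\end{theorem}

We know of no earlier pair of reflexive spaces, separable or not, that are
Lipschitz homeomorphic and not isomorphic. By the result of \cite{HM} quoted
above, the failure of linear embeddability cannot be combined with both
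separability and reflexivity. In this sense Theorems~\ref{thm:main}
and~\ref{thm:uc} are sharp. We do not decide whether a nonisomorphic
separable reflexive pair exists. Such a pair would be a counterexample to
the Schroeder--Bernstein problem, as in \cite{Gowers}, so it needs a
different kind of linear obstruction.

Several ingredients are taken from earlier work. The Hilbert-space map, the
triangular change of variables, graph norms, and localization by
orthogonality originate in \cite{OAI1}. We use the almost isometric version
of the map from \cite[Section~8]{T} and the rearrangement of hybrid sums
from \cite[Section~3]{T}. Replacing the free norm by a norm built from
selected test functions, closed under tail cutoffs and flattening on small
cylinders, is the method of \cite{OAI2}, where it serves to exclude $c_0$.
Our new step is to interpolate, in the manner of \cite{DFJP}, between the
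free norm and a norm with values in $c_0(\ell_2)$. One endpoint supplies
smoothness, and the other leaves enough $\ell_1$ behavior to exclude
$\ell_2$. The spaces in Theorem~\ref{thm:uc} are nonseparable versions of
those used for uniform homeomorphisms in \cite{Ribe,AL85}, and the path of
rotations in its proof is in the spirit of \cite{IP}. Since
\cite{OAI1,OAI2,T} are preprints, we prove everything we need from them.

Section~\ref{sec:prelim} collects elementary lemmas.
Section~\ref{sec:hybrid} derives Theorem~\ref{thm:main} from
Theorem~\ref{thm:absorb}, and Section~\ref{sec:graph} reduces the latter to
a Hilbert-space construction and a lifting theorem. The lifting theorem is
proved in Sections~\ref{sec:interp} and~\ref{sec:local}, and the
construction is carried out in Section~\ref{sec:hilbert}.
Section~\ref{sec:uc}, which is independent of the others, proves
Theorem~\ref{thm:uc}.

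\section{Preliminaries}\label{sec:prelim}

\subsection{Direct sums}
An \emph{embedding} is a bounded linear operator that is bounded below.
Separability of the dual passes to subspaces, to countable $c_0$-sums, and
to countable $\ell_q$-sums with $1<q<\infty$. In a direct sum, $\Pi_n$
denotes the projection onto the first $n$ summands.

\begin{lemma}\label{lem:sums}
Let $E_1,E_2,\ldots$ be Banach spaces.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $Z$ contains no copy of $c_0$ and
$T:Z\to(\bigoplus_jE_j)_{c_0}$ is an embedding, then some $\Pi_nT$ is an
embedding.
\item Let $1<p,q<\infty$ and $p\ne q$. If no $E_j$ contains a copy of
$\ell_p$, then neither does $(\bigoplus_jE_j)_q$ or any finite sum of the
$E_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise we can choose unit vectors $z_k$ and integers
$n_0<n_1<\cdots$ with
$\norm{\Pi_{n_{k-1}}Tz_k}+\norm{(I-\Pi_{n_k})Tz_k}\le2^{-k}$. A tail of
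$(Tz_k)$ is a small perturbation of a seminormalized disjointly supported
sequence, so it spans $c_0$.

(b) Let $T$ be an operator from $\ell_p$ into the sum. Every
infinite-dimensional subspace of $\ell_p$ contains $\ell_p$, so the
coordinates of $T$ are strictly singular. Hence so is each $\Pi_nT$, which
settles finite sums. If $T$ were an embedding, the vectors $z_k$ above could
be chosen as a block basis of $\ell_p$. A tail of this sequence would be
equivalent to the bases of both $\ell_p$ and $\ell_q$.
\end{proof}

\subsection{Asymptotic smoothness}
Let $1<r\le2$ and $C\ge1$. We call a space \emph{$(r,C)$-smooth} if
\begin{equation}\label{eq:smooth}
 \limsup_n\norm{x+x_n}^r\le\norm x^r+C\limsup_n\norm{x_n}^r
\end{equation}
for every $x$ and every weakly null sequence $(x_n)$. When the dual is
separable, the modulus of asymptotic smoothness is computed along weakly
null sequences. In that case \eqref{eq:smooth} implies asymptotic uniform
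smoothness of power type $r$. Hilbert spaces are $(r,1)$-smooth for every
$r\le2$.

\begin{lemma}\label{lem:smooth}
Subspaces, $c_0$-sums and $\ell_p$-sums, $r\le p<\infty$, of $(r,C)$-smooth
spaces are $(r,C)$-smooth. In particular, $c_0(\ell_2)$ is $(2,1)$-smooth.
\end{lemma}
\begin{proof}
Write $p=\infty$ for the $c_0$-sum. We may assume that $x=\Pi_mx$. Let
$a_1,\ldots,a_m$ be the norms of its coordinates, and put $a_{m+1}=0$. Along
a subsequence, the norms of the first $m$ coordinates of $x_n$ and of
$(I-\Pi_m)x_n$ converge, say to $b_1,\ldots,b_{m+1}$. Along this subsequence
the left side of \eqref{eq:smooth} is at most
$\norm{(a_j^r+Cb_j^r)_j}_{p/r}\le\norm a_p^r+C\norm b_p^r$.
\end{proof}

\subsection{Molecules and cutoffs}
Let $H$ be a Hilbert space, and let $\Mol$ be the space of finitely
supported signed measures on $H$ of total mass zero. For a scalar or
vector-valued map $F$ on $H$, write $\pair F\mu=\int F\,d\mu$. The
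\emph{free norm} is
\[
 \norm\mu_\F=\sup\{\pair f\mu:f:H\to\R,\ \Lip(f)\le1\}.
\]
It satisfies $\norm{\pair F\mu}\le\Lip(F)\norm\mu_\F$. Let
$\chi:[0,\infty)\to[0,1]$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and
be affine in between.

\begin{lemma}\label{lem:cutoff}
Let $\varrho:H\to[0,\infty)$ be $1$-Lipschitz, and let $F$ be a Lipschitz
map with $\norm F\le B$ on $\{\varrho\le2\delta\}$. If $\varphi$ is
$\chi(\varrho/\delta)$ or $1-\chi(\varrho/\delta)$, then
$\Lip(\varphi F)\le\Lip(F)+B/\delta$.
\end{lemma}
\begin{proof}
Assume $\varrho(y)\le\varrho(z)$ and write
\[
 \varphi(y)F(y)-\varphi(z)F(z)
 =\varphi(z)(F(y)-F(z))+(\varphi(y)-\varphi(z))F(y).
\]
The last term vanishes unless $\varrho(y)<2\delta$.
\end{proof}

\section{Reduction to the absorption theorem}\label{sec:hybrid}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Theorem~\ref{thm:absorb}]
For $i\ge1$, take a pair $X_i,Y_i$ and a $(1+2^{-i})$-equivalence
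$\psi_i:X_i\to Y_i$ from Theorem~\ref{thm:absorb}. For an integer $p\ge3$
and $k\in\{0,1,\ldots,\infty\}$, let $Z_k^p$ be the $\ell_p$-sum of the
$X_i$ with $i\le k$ and the $Y_i$ with $i>k$. Put
\[
 W^p=\Bigl(\bigoplus_{0\le k<\infty}Z_k^p\Bigr)_{c_0},\qquad
 \X_S=\Bigl(\bigoplus_{m\in\N}W^{m+2}\Bigr)_{c_0}\oplus_\infty
      \Bigl(\bigoplus_{m\in S}Z_\infty^{m+2}\Bigr)_{c_0},
\]
where $\N=\{1,2,\ldots\}$. These spaces have separable duals and are
$(8/7,C)$-smooth by Lemma~\ref{lem:smooth}.

\step{1. The metric assertion.}
Fix $N$. Applying $\psi_i$ in each coordinate $i>N$ defines a map
$A_N:Z_\infty^p\to Z_N^p$. For $k\ge N$, applying $\psi_{k+1}^{-1}$ in
coordinate $k+1$ defines $B_k:Z_k^p\to Z_{k+1}^p$. All these maps are
$(1+2^{-N})$-equivalences. Hence so is
\[
 (z_\infty,(z_k)_{k\ge0})\longmapsto
 (z_0,\ldots,z_{N-1},A_Nz_\infty,B_Nz_N,B_{N+1}z_{N+1},\ldots),
\]
as a map of $Z_\infty^p\oplus_\infty W^p$ onto $W^p$. Using this map for
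$p=m+2$ and all $m\in S$ at once gives a $(1+2^{-N})$-equivalence of $\X_S$
onto $\X_\varnothing$. Assertion (i) follows by composition.

\step{2. The linear assertion.}
If $S\subset T$, then $\X_S$ is a subspace of $\X_T$. For the converse, fix
$m$ and put $p=m+2$. If $m\in S$, then $\X_S$ contains $Z_\infty^p$, and
hence $\ell_p(\ell_2)$. It therefore suffices to show that $\ell_p(\ell_2)$
does not embed into $\X_T$ when $m\notin T$.

Suppose that it does. By Lemma~\ref{lem:sums}(a), it embeds into a finite
sum of spaces $Z_k^q$, and $Z_\infty^p$ is not among them. For finite $k$,
the space $Z_k^p$ is isomorphic to the sum of $Z_0^p$ and $k$ copies of
$\ell_2$. So we have an embedding
\[
 (T_1,T_2):\ell_p(\ell_2)\to F_1\oplus_\infty F_2,
\]
with lower bound $1$, say. Here $F_1$ is a finite sum of copies of $Z_0^p$,
and $F_2$ is a finite sum of copies of $\ell_2$ and of spaces $Z_k^q$ with
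$q\ne p$. The $Y_i$ contain neither $\ell_2$ nor $\ell_p$. By
Lemma~\ref{lem:sums}(b), $F_1$ contains no copy of $\ell_2$, and $F_2$
contains no copy of $\ell_p$.

In the $n$th summand of $\ell_p(\ell_2)$ we can thus find a unit vector
$t_n$ with $\norm{T_1t_n}\le2^{-n-1}$. The $t_n$ span $\ell_p$, and $T_1$
has norm at most $1/2$ on their span. Then $T_2$ embeds this span into
$F_2$, a contradiction. This proves (ii).

The last assertion follows because the subsets of $\N$ contain an antichain
of cardinality continuum.
\end{proof}

\section{Graph norms and reduction to two constructions}\label{sec:graph}

Let $H=(\bigoplus_{n\ge1}H_n)_2$, where the $H_n$ are nonzero
finite-dimensional Euclidean spaces with fixed orthonormal bases. The
\emph{support} of a vector refers to the resulting basis of $H$. Let $P_n$
project onto the first $n$ blocks, and put
\[
 R_n=I-P_n,\qquad r_n(y)=\norm{R_ny}\qquad(n\ge0).
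\]
In particular, $r_0(y)=\norm y$.

\begin{theorem}[The Hilbert-space map]\label{thm:hilbert}
For every $0<\kappa<1/2$ there are such a space $H$ and a bijection
$\Phi=(U,V):H\to H\oplus_2\ell_2$ with $\Phi(0)=0$ for which the following
hold. Here $\Delta(y)=y-U(y)$.
\begin{enumerate}[label=\textup{(D\arabic*)},leftmargin=3.2em]
\item $(1-\kappa)\norm{y-z}\le\norm{\Phi(y)-\Phi(z)}
\le(1+\kappa)\norm{y-z}$. In particular, $\Lip(\Delta)\le3$.
\item $\norm{R_n\Delta(y)}\le2r_n(y)$ for all $n\ge0$.
\item If $m\ge2n$, $P_my=P_mz$ and $r_m(y)=r_m(z)$, then
$P_n\Delta(y)=P_n\Delta(z)$.
\item For all $\Lambda,\eps>0$ and $l\ge1$ there are $\rho>0$ and $l_0$
such that, for every $l'\ge l_0$, the vectors $R_{l'}\Delta(y)$ and
$R_{l'}\Delta(z)$ have disjoint supports whenever
\[
 \norm y,\norm z\le\Lambda,\qquad r_{l'}(y),r_{l'}(z)\le\rho,\qquad
 \norm{P_l(y-z)}\ge\eps.
\]
\end{enumerate}
\end{theorem}

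\begin{theorem}[Lifting]\label{thm:lift}
For $\Delta$ as above, there are a Banach space $A$, a bounded linear map
$Q:A\to H$ and a $1$-Lipschitz map $d:H\to A$ such that $d(0)=0$ and
$Qd=\Delta$. The space $A$ has separable dual, is $c_0$-saturated, and is
$(8/7,C)$-smooth for an absolute constant $C$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:absorb} assuming
Theorems~\ref{thm:hilbert} and~\ref{thm:lift}]
Choose $\kappa$ with $(1-\kappa)^{-1}\le1+\eps$. Let $Y=A$ and
$X=A\times\ell_2$, with norms
\[
 \norm\nu_Y=\max\{\norm{Q\nu},\kappa\norm\nu_A\},\qquad
 \norm{(\mu,v)}_X=\max\{\norm{(Q\mu,v)}_{H\oplus_2\ell_2},
                         \kappa\norm\mu_A\}.
\]
Then $Y$ is isomorphic to $A$, the space $X$ is isomorphic to
$Y\oplus\ell_2$, and $\norm{(0,v)}_X=\norm v$. Both spaces embed
isometrically into the $\ell_\infty$-sum of $A$ and a Hilbert space. They
are therefore $(8/7,C)$-smooth.

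Define $G:Y\to X$ by
\[
 G(\nu)=\bigl(\nu-d(Q\nu),\,V(Q\nu)\bigr).
\]
If $G(\nu)=(\mu,v)$, then $Q\mu=U(Q\nu)$, so $(Q\mu,v)=\Phi(Q\nu)$.
Conversely, given $(\mu,v)\in X$, put $y=\Phi^{-1}(Q\mu,v)$ and
$\nu=\mu+d(y)$. Then $Q\nu=U(y)+\Delta(y)=y$, and $G(\nu)=(\mu,v)$. Thus $G$
is a bijection, with inverse given by this formula, and $G(0)=0$.

By (D1) and $\Lip(d)\le1$, each of the two terms in the norm of
$G(\nu)-G(\nu')$ is at most $(1+\kappa)\norm{\nu-\nu'}_Y$. For the inverse,
let $D$ be the distance between two points of $X$, and let $y,y'$ and
$\nu,\nu'$ correspond to them. Then
\[
 \norm{Q\nu-Q\nu'}=\norm{y-y'}\le\frac D{1-\kappa},\qquad
 \kappa\norm{\nu-\nu'}_A\le D+\frac{\kappa D}{1-\kappa}=\frac D{1-\kappa}.
\]
Hence $G^{-1}$ is a $(1+\eps)$-equivalence.
\end{proof}

\section{The interpolation space}\label{sec:interp}

We construct the space $A$ and verify all of Theorem~\ref{thm:lift} except
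$c_0$-saturation.

\subsection{Test functions}
A \emph{basic cutoff} is a function $\chi_{l,\delta}=\chi(r_l/\delta)$,
where $l\ge0$ and $\delta$ is dyadic, that is, an integer power of $2$.
Enumerate the finite lists of basic cutoffs as
$\Theta^{(1)},\Theta^{(2)},\ldots$, starting with the empty list. A list
also denotes the product of its terms, and $q(\Theta)$ is its length. Put
$n(\Theta^{(1)})=0$. For $k\ge2$, let $n(\Theta^{(k)})$ be the maximum of
$k$ and the indices $l$ that occur in $\Theta^{(k)}$. Define
\[
 J_\Theta=\frac{\Theta\,R_{n(\Theta)}\Delta}{3+4q(\Theta)}:H\to H.
\]
By (D2), $\norm{R_{n(\Theta)}\Delta}\le2r_l$ for every index $l$ in
$\Theta$. Applying Lemma~\ref{lem:cutoff} once for each term of $\Theta$
gives $\Lip(J_\Theta)\le1$. Also
$\norm{J_{\Theta^{(k)}}(y)}\le r_k(y)\to0$ as $k\to\infty$.

For $b\in H$, put $g_b(y)=\pair{\Delta(y)}b$. Call $b$ \emph{rational} if it
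has finite support and rational coordinates. An \emph{elementary function}
is a product $u=\Theta g_b$, where $b\in R_{n(\Theta)}H$ is rational and
$\norm b\le1$. Such a function satisfies $|u(y)|\le2\norm y$. Fix an
enumeration of the elementary functions.

For $m\ge1$, fix a unit vector $e_m'\in H_{m+1}$ and define the
$1$-Lipschitz map
\[
 T_my=P_my+r_m(y)e_m'.
\]
By (D3), each elementary $u$ satisfies $u\circ T_m=u$ for all large $m$. Let
$D_m$ be a finite $(1/m)$-net of the ball of radius $m$ in $P_{m+1}H$. For
$u$ among the first $m$ elementary functions, consider the following
functions:
\begin{enumerate}[label=\textup{(N\arabic*)},leftmargin=3.2em]
\item $(1-\chi_{0,2^m})u$;
\item $(1-\chi_{m,\delta})u$, if $u$ is bounded and
$\delta\in[2^{-m},2^m]$ is dyadic;
\item $h(y)=\chi\bigl(\tfrac m2\norm{T_my-a}\bigr)\bigl(u(y)-u(a)\bigr)$, if
$u\circ T_m=u$ and $a\in D_m$.
\end{enumerate}
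All are Lipschitz by Lemma~\ref{lem:cutoff}. In (N3) we have
$|u(y)-u(a)|\le\Lip(u)\norm{T_my-a}$, and therefore
\begin{equation}\label{eq:hole}
 \Lip(h)\le3\Lip(u),\qquad \norm h_\infty\le\frac4m\Lip(u).
\end{equation}
Discard the zero functions. Divide those in (N1) and (N2) by their own
Lipschitz constants, and those in (N3) by $3\Lip(u)$. This gives a finite
set $\mathcal N_m$ of $1$-Lipschitz functions. Each is bounded by $2/m$ on
the ball of radius $m$ in $P_mH$. These balls increase and have dense union,
so $\max_{f\in\mathcal N_m}|f(y)|\to0$ for every $y\in H$.

List the maps $J_\Theta$ and the members of all the $\mathcal N_m$ in one
sequence $(J_k)$. Each $J_k$ is $1$-Lipschitz, and $J_k\to0$ pointwise.
Hence
\[
 p(\mu)=\sup_k\norm{\pair{J_k}\mu}
\]
is a seminorm on $\Mol$ with $p\le\norm\cdot_\F$. The associated Banach
space $E$ embeds isometrically into $c_0(\ell_2)$. For $f:H\to\R$, let
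$p^*(f)\in[0,\infty]$ be the least constant such that
$|\pair f\mu|\le p^*(f)p(\mu)$ on $\Mol$. By construction,
\begin{equation}\label{eq:elem}
 \max\{\Lip(\Theta g_b),\,p^*(\Theta g_b)\}\le(3+4q(\Theta))\norm b
 \qquad(b\in R_{n(\Theta)}H).
\end{equation}
Moreover, $p^*(f)\le\Lip(f)$ for $f$ in (N1) or (N2), and
$p^*(h)\le3\Lip(u)$ for $h$ in (N3).

\subsection{The norm}
For $t>0$ and $\mu\in\Mol$, put
\[
 K_t(\mu)=\inf\bigl\{\max\{\norm\nu_\F,\,tp(\omega)\}:
 \mu=\nu+\omega,\ \nu,\omega\in\Mol\bigr\},
\]
and define
\[
 \norm\mu_A=\sup_{t\ge1}t^{-1/4}K_t(\mu).
\]
We have $K_t\le\min\{\norm\cdot_\F,tp\}$ for all $t$, and $p\le2K_t$ for
$t\ge1$. Also $K_t\le K_{t'}\le(t'/t)K_t$ for $t\le t'$. It follows that
\begin{equation}\label{eq:K}
 \tfrac12p(\mu)\le\norm\mu_A\le\norm\mu_\F,\qquad
 K_t(\mu)\le2t^{1/4}\norm\mu_A\quad(t>0).
\end{equation}
Let $A$ be the Banach space associated with $\norm\cdot_A$, and let
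$d(y)=\delta_y-\delta_0$ and $Q\mu=\pair\Delta\mu$. Since
$J_{\Theta^{(1)}}=\Delta/3$, \eqref{eq:K} shows that $Q$ extends boundedly
to $A$ and that $\Lip(d)\le1$. Clearly $Qd=\Delta$.

For $j\ge0$, let $E_j$ be $E$ with the equivalent norm $2^{-j/4}K_{2^j}$.
Since $K_t\le\norm\cdot_\F$, the diagonal map is an embedding
\begin{equation}\label{eq:diag}
 A\longrightarrow\Bigl(\bigoplus_{j\ge0}E_j\Bigr)_{c_0}.
\end{equation}
In particular, $A^*$ is separable.

Suppose that $\Lip(f)\le\alpha$ and $p^*(f)\le\beta$, where
$0<\alpha\le\beta$. Then $|\pair f\mu|\le(\alpha+\beta/t)K_t(\mu)$, and the
choice $t=\beta/\alpha$ gives
\begin{equation}\label{eq:interp}
 |\pair f\mu|\le2\alpha^{3/4}\beta^{1/4}\norm\mu_A.
\end{equation}

\subsection{Smoothness of $A$}

\begin{proposition}
The space $A$ is $(8/7,C)$-smooth for an absolute constant $C$.
\end{proposition}
\begin{proof}
Let $\norm\mu_A\le1$, and let $(\mu_n)$ be weakly null with
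$\norm{\mu_n}_A\le s$, where $0<s\le1/2$. We show that
\begin{equation}\label{eq:aus}
 \limsup_n\norm{\mu+\mu_n}_A\le1+18s^{8/7}.
\end{equation}
This gives \eqref{eq:smooth} by homogeneity, since for $s>1/2$ the triangle
inequality suffices. By density we may assume that $\mu,\mu_n\in\Mol$.

Choose $t_0\ge1$ with $t_0^{-1/4}\norm\mu_\F\le1/2$. For $t\ge t_0$ we have
$t^{-1/4}K_t(\mu+\mu_n)\le1/2+s\le1$. On $[1,t_0]$ the functions
$t\mapsto t^{-1/4}K_t(\mu+\mu_n)$ are equicontinuous. So it suffices to
bound them at one fixed $t$, and we may pass to subsequences.

Apply \eqref{eq:K} at the parameter $s^{4/7}t$ to write
$\mu_n=\nu_n+\omega_n$ with
\[
 \norm{\nu_n}_\F\le3s^{8/7}t^{1/4},\qquad
 tp(\omega_n)\le3s^{4/7}t^{1/4}.
\]
Since $E^*$ is separable, we may assume that $(\omega_n)$ is weakly Cauchy
in $E$. By Mazur's theorem there are convex combinations $\bar\mu_n$ of the
$\mu_m$, $m\ge n$, with $p(\bar\mu_n)\to0$. Let $\bar\nu_n$ and
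$\bar\omega_n$ be the corresponding combinations of the $\nu_m$ and
$\omega_m$. Then
\[
 \mu_n=(\nu_n-\bar\nu_n)+\omega_n',\qquad
 \omega_n'=\omega_n-\bar\omega_n+\bar\mu_n,
\]
and $(\omega_n')$ is weakly null in $E$.

Given $\eta>0$, write $\mu=\nu+\omega$ with
$\max\{\norm\nu_\F,tp(\omega)\}\le(1+\eta)t^{1/4}$. Then
\[
 \norm{\nu+\nu_n-\bar\nu_n}_\F\le(1+\eta+6s^{8/7})t^{1/4}.
\]
Since $E$ is $(2,1)$-smooth,
\[
 \limsup_n tp(\omega+\omega_n')
 \le\bigl((1+\eta)^2+36s^{8/7}\bigr)^{1/2}t^{1/4}.
\]
Letting $\eta\to0$ proves \eqref{eq:aus}.
\end{proof}

\section{Localization and $c_0$-saturation}\label{sec:local}

The next proposition prevents the coordinates $J_\Theta$ from detecting a
copy of $\ell_2$ in $A$.

\begin{proposition}\label{prop:local}
Let $\mu_i\in\Mol$ satisfy
\begin{equation}\label{eq:upper}
 \Bigl\lVert\sum_{i\in I}\pm\mu_i\Bigr\rVert_A\le B|I|^{1/2}
\end{equation}
for all finite sets $I$ and all signs. Let $b_i\in R_{n_i}H$ be rational,
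with $\norm{b_i}\le1$ and $n_i\to\infty$. Then
$\pair{\Theta_0g_{b_i}}{\mu_i}\to0$ for every list $\Theta_0$.
\end{proposition}

We keep these hypotheses in the two lemmas below. For a fixed list $\Theta$,
the function $\Theta g_{b_i}$ is elementary for all large $i$.

\subsection{Auxiliary estimates}
The \emph{active set} of a function consists of the points that have no
neighborhood on which the function is constant. It lies in the closed
support.

\begin{lemma}\label{lem:disjoint}
Let $i_1<i_2<\cdots$. Suppose that the functions $f_j$ have pairwise
disjoint active sets and that $\max\{\Lip(f_j),p^*(f_j)\}\le L$ for all $j$.
Then $\pair{f_j}{\mu_{i_j}}\to0$.
\end{lemma}
\begin{proof}
Fix a set $I$ of $N$ indices. Every signed sum of the $f_j$, $j\in I$, is
locally $L$-Lipschitz and hence $L$-Lipschitz on $H$. Its $p^*$-norm is at
most $NL$. Let $\sigma_j$ be the sign of $\pair{f_j}{\mu_{i_j}}$, and
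average over independent random signs $\epsilon_j$. By \eqref{eq:interp} and
\eqref{eq:upper},
\[
 \sum_{j\in I}|\pair{f_j}{\mu_{i_j}}|
 =\mathbb E\Bigl\langle\sum_{j\in I}\epsilon_j\sigma_jf_j,
                  \sum_{j\in I}\epsilon_j\mu_{i_j}\Bigr\rangle
 \le2LBN^{3/4}.
\]
So only finitely many terms exceed any given positive number.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $\Theta$ be a list.
\begin{enumerate}[label=\textup{(\alph*)}]
\item As $\Lambda\to\infty$ through dyadic values,
$\limsup_i|\pair{(1-\chi_{0,\Lambda})\Theta g_{b_i}}{\mu_i}|\to0$.
\item If $\Theta$ has a term $\chi_{0,\Lambda}$ and $\delta$ is dyadic, then
$\limsup_i|\pair{(1-\chi_{l,\delta})\Theta g_{b_i}}{\mu_i}|\to0$ as
$l\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that one of the assertions fails. Then there is $a>0$ for which the
following recursion is possible. At stage $j$, choose a cutoff
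$\varphi_j=\chi_{0,\Lambda_j}$ in case (a), or $\varphi_j=\chi_{l_j,\delta}$
in case (b), with $\Lambda_j$ or $l_j$ as large as we wish. Next choose
$i_j>i_{j-1}$ so that $u_j=\Theta g_{b_{i_j}}$ and $u_j'=\varphi_ju_j$ are
elementary and
\[
 |\pair{u_j-u_j'}{\mu_{i_j}}|\ge a.
\]
Put $\zeta_j=\chi_{0,2^{m_j}}$ in case (a) and $\zeta_j=\chi_{m_j,\delta/4}$
in case (b). Take $m_j$ so large that $\zeta_j=1$ on the support of
$\mu_{i_j}$, and that $(1-\zeta_j)u_j$ and $(1-\zeta_j)u_j'$ are among the
functions (N1) or (N2) for $m=m_j$. The function
\[
 f_j=\zeta_j(u_j-u_j')=u_j-u_j'-(1-\zeta_j)u_j+(1-\zeta_j)u_j'
\]
then satisfies $|\pair{f_j}{\mu_{i_j}}|\ge a$.

The four terms on the right have Lipschitz constants bounded independently
of $j$. This follows from \eqref{eq:elem} and Lemma~\ref{lem:cutoff}, since
$|u_j|$ and $|u_j'|$ are bounded by $2\norm y$ in case (a) and by $4\Lambda$
in case (b). Their $p^*$-norms are then bounded as well, by \eqref{eq:elem}
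and the sentence following it.

In the two cases, the closed support of $f_j$ lies in
\[
 \{\Lambda_j\le\norm y\le2^{m_j+1}\}\qquad\text{and}\qquad
 \{r_{l_j}\ge\delta,\ r_{m_j}\le\delta/2\},
\]
respectively. Taking $\Lambda_{j+1}>2^{m_j+1}$ in the first case and
$l_{j+1}\ge m_j$ in the second makes these sets pairwise disjoint. This
contradicts Lemma~\ref{lem:disjoint}.
\end{proof}

\subsection{Proof of the localization statement}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that, after passing to a subsequence,
$|\pair{\Theta_0g_{b_i}}{\mu_i}|\ge4a>0$ for all $i$. Put
$L=3+4(q(\Theta_0)+3)$, and choose $0<\eta<1$ with $2LB\eta^{3/4}\le a/2$.

\step{1. Restriction to a thin tube.}
Choose $\Lambda$ so that the upper limit in Lemma~\ref{lem:tight}(a) for
$\Theta_0$ is less than $a$. Fix a dyadic $\eps>0$. By
Lemma~\ref{lem:tight}(b), we can choose $l\ge1$ so that inserting the
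further factor $\chi_{l,\eps}$ changes the pairing by less than $a$ for
large $i$. Apply (D4) to $3\Lambda$, $\eps$ and $l$ to obtain $\rho$ and
$l_0$, and take a dyadic $\delta\le\rho/3$. By Lemma~\ref{lem:tight}(b)
again, choose $l'\ge l_0$ so that inserting $\chi_{l',\delta}$ also changes
the pairing by less than $a$ for large $i$. With
$\Theta=\Theta_0\chi_{0,\Lambda}\chi_{l,\eps}\chi_{l',\delta}$, we obtain
\begin{equation}\label{eq:detect}
 |\pair{\Theta g_{b_i}}{\mu_i}|\ge a\qquad\text{for all large }i.
\end{equation}
The closed support of $\Theta$ lies in the open set
\[
 \Omega=\{y:\norm y<3\Lambda,\ r_l(y)<3\eps,\ r_{l'}(y)<3\delta\}.
\]
If $y,z\in\Omega$ and $\norm{y-z}\ge7\eps$, then $\norm{P_l(y-z)}\ge\eps$.
By (D4), the vectors $R_{l'}\Delta(y)$ and $R_{l'}\Delta(z)$ then have
disjoint supports.

\step{2. Restriction to a small ball.}
Fix $i$ so large that \eqref{eq:detect} holds and $n_i\ge n(\Theta)$, and
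write $b=b_i$. For $y\in\Omega$, let $I(y)$ be the union of the supports of
the vectors $R_{l'}\Delta(y')$ with $y'\in\Omega$ and $\norm{y'-y}<\eps$.
Then $I(y)\cap I(z)=\varnothing$ whenever $\norm{y-z}\ge9\eps$.

Call $y\in\Omega$ \emph{heavy} if $\norm{b\mathbf1_{I(y)}}>\eta$. Since
$\norm b\le1$, a $9\eps$-separated set of heavy points has at most
$\eta^{-2}$ elements. Let $z_1,\ldots,z_N$ be a maximal such set. Let $I_j$
be the union of the sets $I(y)$ over the heavy points $y$ with
$\norm{y-z_j}<9\eps$. By restricting coordinates, write
\[
 b=b^0+b^1+\cdots+b^N,
\]
where $b^j$ is supported in $I_j$ for $j\ge1$, and $b^0$ is supported
outside $I_1\cup\cdots\cup I_N$. Each $\Theta g_{b^j}$ is elementary.

For every $y\in\Omega$ we have $\norm{b^0\mathbf1_{I(y)}}\le\eta$; if $y$ is
heavy, this vector is zero. Near $y$, the function $\Theta g_{b^0}$ agrees
with $\Theta g_{b^0\mathbf1_{I(y)}}$, which is $L\eta$-Lipschitz by
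\eqref{eq:elem}. Near a point outside $\Omega$ it vanishes. Thus
$\Lip(\Theta g_{b^0})\le L\eta$, while $p^*(\Theta g_{b^0})\le L$. By
\eqref{eq:interp},
\[
 |\pair{\Theta g_{b^0}}{\mu_i}|\le2L\eta^{3/4}B\le a/2.
\]
Hence some $j\ge1$ satisfies
$|\pair{\Theta g_{b^j}}{\mu_i}|\ge a':=a\eta^2/2$.

If $\Theta(y)g_{b^j}(y)\ne0$, then $y\in\Omega$, and the support of
$R_{l'}\Delta(y)$ meets that of $R_{l'}\Delta(y')$ for some $y'\in\Omega$
within $10\eps$ of $z_j$. By Step~1, $\norm{y-z_j}<17\eps$.

The numbers $L$ and $a'$ do not depend on $\eps$. Letting $\eps\to0$, we
therefore find indices $i_1<i_2<\cdots$ and elementary functions $u_k$ such
that
\[
 \max\{\Lip(u_k),p^*(u_k)\}\le L,\qquad |\pair{u_k}{\mu_{i_k}}|\ge a',
\]
and the $u_k$ are supported in closed balls whose radii tend to zero.

\step{3. Separation of the active sets.}
Along a subsequence, the centers of these balls are either uniformly
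separated or convergent. In the first case the supports are eventually
pairwise disjoint, which contradicts Lemma~\ref{lem:disjoint}.

In the second case, let $z$ be the limit. Then $u_k$ is supported in the
closed ball $\overline B(z,s_k)$, where $0<s_k\to0$. Fix $k$. For large $m$,
choose $a_m\in D_m$ with $\norm{a_m-T_mz}\le1/m$, and let $h$ be the
function (N3) associated with $u_k$ and $a_m$. Then $u_k-h$ is constant on
$B(z,1/m)$. If $h(y)\ne0$, then $\norm{T_my-T_mz}\le5/m$, and consequently
$\norm{y-z}\le10/m+2r_m(z)$. Also $\pair h{\mu_{i_k}}\to0$ as $m\to\infty$,
by \eqref{eq:hole} and the finiteness of the support of $\mu_{i_k}$.

For a sufficiently large $m=m_k$, the function $f_k=u_k-h$ thus satisfies
\[
 \max\{\Lip(f_k),p^*(f_k)\}\le4L,\qquad |\pair{f_k}{\mu_{i_k}}|\ge a'/2,
\]
and its active set lies in $\{y:1/m_k\le\norm{y-z}\le s_k\}$. These annuli
are pairwise disjoint along a subsequence. This again contradicts
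Lemma~\ref{lem:disjoint}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:lift}]
Suppose that a closed infinite-dimensional subspace $Z\subset A$ contains no
copy of $c_0$. Lemma~\ref{lem:sums}(a), applied to \eqref{eq:diag}, shows
that $p$ is equivalent to the norm of $A$ on $Z$. A second application, now
to $E\subset c_0(\ell_2)$, shows that finitely many of the maps
$\mu\mapsto\pair{J_k}\mu$ define an embedding of $Z$. Thus $Z$ has a basis
$(x_i)$ equivalent to the unit vector basis of $\ell_2$.

The scalar coordinates of $x_i$ tend to zero. After passing to a
subsequence, there is therefore a list $\Theta_0$ with
$\inf_i\norm{\pair{J_{\Theta_0}}{x_i}}>0$. Choose $\mu_i\in\Mol$ with
$\norm{\mu_i-x_i}_A\le2^{-i}$. Then \eqref{eq:upper} holds for some $B$. The
vectors $\pair{J_{\Theta_0}}{\mu_i}$ are weakly null in $H$ and are
eventually bounded away from zero. Since each $P_n$ has finite rank, we can
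choose rational $b_i\in R_{n_i}H$, with $\norm{b_i}\le1$ and $n_i\to\infty$,
such that $\liminf_i\pair{\Theta_0g_{b_i}}{\mu_i}>0$. This contradicts
Proposition~\ref{prop:local}.
\end{proof}

\section{The Hilbert-space construction}\label{sec:hilbert}

We prove Theorem~\ref{thm:hilbert} by a condensed form of the construction
in \cite[Section~5]{OAI1} and \cite[Section~8]{T}. Put $c=\kappa/32$.

\subsection{The variable directions}
For $k\ge1$, take a finite $(4k)^{-1}$-net $G_k$ of the cube $[-k,k]^k$ in
the Euclidean metric, and let $S_k=\R^{G_k}$. For $a$ in the cube, let
$W_k(a)$ be the normalization of the vector
\[
 \bigl(((2k)^{-1}-\norm{a-g})_+\bigr)_{g\in G_k},
\]
whose norm is at least $(4k)^{-1}$. Extend $W_k$ to $\R^k$ by the
nearest-point projection onto the cube. Then $W_k$ has a finite Lipschitz
constant $L_k$. Points of the cube at distance at least $1/k$ have images
with disjoint supports. Put $S_0=\R$, $W_0=1$ and $L_0=0$.

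Let $H_n$ be the orthogonal sum of copies of $S_0,\ldots,S_{n-1}$. Order the
basis of $H$ block by block. Let $\pi_ky\in\R^k$ consist of the first $k$
coordinates of $y$; these belong to the first $k$ blocks.

Define $\gamma(r)=c/(r\log(e/r))$ for $0<r\le1$, and $\gamma(r)=0$ for
$r>1$. This function is nonincreasing and is not integrable at $0$, while
$\int_0^\infty2r\gamma(r)^2\,dr=2c^2$. Write $t_n(y)=r_{n-1}(y)$. Since
$\norm{y_n}^2=t_n(y)^2-t_{n+1}(y)^2$, comparison with this integral gives
\[
 \sum_{t_n(y)>0}\norm{y_n}^2\gamma(t_n(y))^2\le2c^2.
\]
If $y_{2n}\ne0$, then $\gamma(t_n(y))\le\gamma(t_{2n}(y))$. Hence
\begin{equation}\label{eq:energy}
 \sum_{t_n(y)>0}(\norm{y_n}^2+\norm{y_{2n}}^2)\gamma(t_n(y))^2\le4c^2.
\end{equation}

Choose $1>\rho_1>\sigma_1>\rho_2>\sigma_2>\cdots\to0$ with
$\gamma(\rho_k)\ge L_k$ and $\int_{\sigma_k}^{\rho_k}\gamma=\pi/2$. We
define a path $\theta(r)=(\theta_k(r))_{k\ge0}$ of unit vectors in $\ell_2$.
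It equals $e_0$ for $r\ge\rho_1$ and $e_k$ on $[\rho_{k+1},\sigma_k]$. On
$[\sigma_k,\rho_k]$ it equals
\[
 (\cos\alpha)e_{k-1}+(\sin\alpha)e_k,\qquad\alpha=\int_r^{\rho_k}\gamma.
\]
The vector $\theta(\max\{r,\rho_n\})$ is supported in $\{0,\ldots,n-1\}$. We
can therefore define a continuous unit vector field by
\[
 w_n(y)=\bigl(\theta_k(\max\{t_n(y),\rho_n\})\,W_k(\pi_ky)\bigr)_{k<n}
 \in H_n.
\]
A level $k\ge1$ occurs in $w_n(y)$ only if $t_n(y)<\rho_k$. In that case
$L_k\le\gamma(t_n(y))$, provided that $t_n(y)>0$. The speed of $\theta$ is
at most $\gamma$. Changing first the vectors $W_k$ and then the
coefficients, we obtain
\begin{equation}\label{eq:w}
 \norm{w_n(y)-w_n(z)}\le2\gamma(t_n(y))\norm{y-z}
 \qquad\text{if }0<t_n(y)\le t_n(z).
\end{equation}

\subsection{The map and its properties}
Let $\xi=(\xi_n)$ be a sequence of unit vectors $\xi_n\in H_n$. With
$\beta_n=\pair{y_n}{\xi_n}$, put
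\[
 \Phi_\xi y=\bigl((y_n+(\beta_{2n}-\beta_n)\xi_n)_n,\ (\beta_{2n-1})_n\bigr).
\]
This is a linear isometry of $H$ onto $H\oplus_2\ell_2$. Its inverse sends
$(u,v)$ to the vector with blocks
\begin{equation}\label{eq:inverse}
 u_n-\pair{u_n}{\xi_n}\xi_n+c_n\xi_n,\qquad
 c_{2m}=\pair{u_m}{\xi_m},\quad c_{2m-1}=v_m.
\end{equation}
For a second such sequence $\zeta$, put
$\delta_n=\pair{y_n}{\xi_n-\zeta_n}$. Then $\Phi_\xi y-\Phi_\zeta y$ equals
\[
 \bigl(((\beta_{2n}-\beta_n)(\xi_n-\zeta_n))_n,0\bigr)
 +\bigl((\delta_{2n}\zeta_n)_n,(\delta_{2n-1})_n\bigr)
 -\bigl((\delta_n\zeta_n)_n,0\bigr).
\]
Estimating the three terms separately gives
\begin{equation}\label{eq:compare}
 \norm{\Phi_\xi y-\Phi_\zeta y}\le
 4\Bigl(\sum_n(\norm{y_n}^2+\norm{y_{2n}}^2)
 \norm{\xi_n-\zeta_n}^2\Bigr)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Define $\Phi(y)=\Phi_{w(y)}y$. Given $y$ and $z$, let $\xi_n=w_n(z)$ if
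$t_n(y)\le t_n(z)$, and $\xi_n=w_n(y)$ otherwise. By \eqref{eq:energy},
\eqref{eq:w} and \eqref{eq:compare}, both $\norm{\Phi(y)-\Phi_\xi y}$ and
$\norm{\Phi(z)-\Phi_\xi z}$ are at most $16c\norm{y-z}$. Since $\Phi_\xi$ is
a linear isometry, (D1) follows.

To prove surjectivity, fix $(u,v)$. By \eqref{eq:inverse}, there is
$(a_n)\in\ell_2$ such that every $\Phi_\xi^{-1}(u,v)$ lies in the compact
convex set $\{y:\norm{y_n}\le a_n\text{ for all }n\}$. On this set the map
$y\mapsto\Phi_{w(y)}^{-1}(u,v)$ is blockwise continuous, and hence
continuous. Schauder's theorem gives a fixed point $y$, and $\Phi(y)=(u,v)$.

With $\beta_n(y)=\pair{y_n}{w_n(y)}$, we have
\[
 \Delta(y)_n=(\beta_n(y)-\beta_{2n}(y))\,w_n(y).
\]
This gives (D2). It also gives (D3), because for $j\le m$ the vector
$w_j(y)$ is determined by $P_my$ and $r_m(y)$.

For (D4), take an integer $K\ge\max\{\Lambda,1/\eps,\dim P_lH\}$, and put
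$l_0=K$ and $\rho=\rho_{K+1}$. Let $y,z$ be as in (D4), and let
$n>l'\ge K$. Only levels $k\ge K$ occur in $w_n(y)$ and $w_n(z)$. For these
levels, $\pi_ky$ and $\pi_kz$ lie in $[-k,k]^k$ and are at distance at least
$\eps\ge1/k$. Thus $w_n(y)$ and $w_n(z)$ have disjoint supports.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:absorb}.

\section{The uniformly convex example}\label{sec:uc}

Here each coordinate of $\ell_2(\Gamma)$ is sent to a summand
$\ell_{p_j}(\Gamma)$ chosen according to its relative size. Only boundedly
many coordinates exceed a given relative size, and on so few coordinates the
$\ell_{p_j}$-norm is almost Euclidean.

\begin{proof}[Proof of Theorem~\ref{thm:uc}]
All exponents lie in $[3/2,2]$, so the summands have a common modulus of
convexity, as do their duals. Day's theorem on $\ell_2$-sums \cite{Day}
gives uniform convexity and uniform smoothness. By Pitt's theorem, every
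operator from $\ell_2(\Gamma)$ to $\ell_{p_j}(\Gamma)$ is compact. Every
operator from $\ell_2(\Gamma)$ to $Y$ therefore has separable range and is
not an embedding. It remains to construct the homeomorphisms.

Write elements of $X$ as arrays $x=(x_{\gamma,j})_{\gamma\in\Gamma,\,j\ge0}$.
Column $0$ belongs to $\ell_2(\Gamma)$, and we set $p_0=2$. Elements of $Y$
are arrays without column $0$. Let $x_\gamma$ denote a row, and let
$|\cdot|$ denote the Euclidean norm of a row or of an array. Thus
$|x|\le\norm x$. The arrays with finitely many nonzero rows form dense
subspaces $X_0\subset X$ and $Y_0\subset Y$.

\step{1. A path of isometries.}
Fix $\eps>0$, and put $s_k=\exp(-(k-1)\pi/(2\eps))$ for $k\ge1$. Choose
$1\le j_1<j_2<\cdots$ so that
\begin{equation}\label{eq:pj}
 (2s_{k+1}^{-2})^{1/p_{j_k}-1/2}\le1+\eps,
\end{equation}
and write $f_k=e_{j_k}$. Define a surjective isometry
$U_k:\ell_2(\{0\}\cup\N)\to\ell_2(\N)$ by
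\[
 U_ke_0=f_k,\qquad U_kf_i=-f_{i+1}\quad(i\ge k),
\]
with all other basis vectors fixed.

Let $O_k(\alpha)$ be the rotation of the plane spanned by $f_k$ and
$f_{k+1}$ that takes $f_k$ to $(\cos\alpha)f_k+(\sin\alpha)f_{k+1}$. Then
$O_k(\pi/2)U_k=U_{k+1}$. The formula
\[
 U(s)=O_k\bigl(\eps\log(s_k/s)\bigr)U_k\qquad(s_{k+1}\le s\le s_k)
\]
therefore defines a path of surjective isometries on $(0,1]$, with
\begin{equation}\label{eq:path}
 \norm{U(s)-U(s')}\le\eps\,|\log s-\log s'|.
\end{equation}
The operator $U(s)$ fixes every basis vector except $e_0$ and those $f_k$
for which $s>s_{k+1}$.

\step{2. The map.}
Define $F:X_0\to Y_0$ by
\[
 F(x)_\gamma=U(|x_\gamma|/|x|)\,x_\gamma,
\]
with zero rows sent to zero. This map preserves every $|x_\gamma|$, and
hence $|x|$. So it is a bijection, and its inverse is given by the same
formula with $U(s)^{-1}$ in place of $U(s)$.

\step{3. The Lipschitz estimate.}
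Consider $F$ along a segment in $X_0$ with direction $z$. Only finitely many
rows are involved, and on them the norm is equivalent to $|\cdot|$. Each row
either vanishes identically on the segment or vanishes at no more than one
point. Thus $F$ is continuous on the segment and is locally Lipschitz away
from finitely many points. It suffices to bound its derivative at a point
$x$ of differentiability outside this finite set.

Put $\lambda_\gamma=|x_\gamma|/|x|$. Mark all the entries $(\gamma,0)$, and
mark $(\gamma,j_k)$ if $\lambda_\gamma\ge s_{k+1}$. Since
$\sum_\gamma\lambda_\gamma^2=1$, column $j_k$ has at most $s_{k+1}^{-2}$
marked entries. For an array $w$, let $w'$ and $w''$ be its marked and
unmarked parts, and put
\[
 N(w)=\bigl(|w'|^2+\norm{w''}^2\bigr)^{1/2}.
\]
The $\ell_p$-norm of a column with $n$ marked entries is the $\ell_p$-norm
of $n+1$ numbers: those entries and the norm of the unmarked part. By
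\eqref{eq:pj},
\begin{equation}\label{eq:N}
 |w|\le N(w)\le\norm w\le(1+\eps)N(w).
\end{equation}

For $s$ near $\lambda_\gamma$, the isometry $U(s)$ fixes the unmarked
coordinates of row $\gamma$ and maps its marked coordinates onto the marked
coordinates in $Y$. The derivative of $F$ along the segment is therefore
$Lz+\eta$, where $(Lz)_\gamma=U(\lambda_\gamma)z_\gamma$, and $\eta$ is
supported on marked entries. Rows that vanish identically contribute
nothing. We have $N(Lz)=N(z)$. By \eqref{eq:path},
\[
 |\eta_\gamma|\le\eps|x_\gamma|
 \Bigl(\frac{|z_\gamma|}{|x_\gamma|}+\frac{|z|}{|x|}\Bigr),
\]
so $N(\eta)=|\eta|\le2\eps|z|$. Now \eqref{eq:N} gives
\[
 \norm{Lz+\eta}\le(1+\eps)(1+2\eps)\norm z.
\]

The path $U(s)^{-1}$ also satisfies \eqref{eq:path} and respects the marked
coordinates, so the same bound holds for $F^{-1}$. Both maps extend to the
completions, where they remain inverse to each other. We obtain a
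$(1+\eps)(1+2\eps)$-equivalence of $X$ onto $Y$. Since $\eps$ was arbitrary,
the theorem follows.
\end{proof}

\end{document}
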